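# Exponential mixing implies exponential large deviations, and a sharp converse to Young's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a $C^{1+\alpha}$ diffeomorphism, or local diffeomorphism, which is exponentially mixing for a smooth measure satisfies exponential large deviation bounds for every continuous observable. No hyperbolicity is assumed. For local diffeomorphisms with an absolutely continuous measure whose Lyapunov exponents are positive, we then reverse Young's theorem without loss. Correlations against $L^\infty$ decay exponentially if and only if there is an aperiodic Young tower with exponential tail. They are $O(n^{-\beta})$ if and only if there is one with tail $O(n^{-\beta-1})$.

## 1. Introduction

Let $M$ be a closed connected Riemannian manifold of dimension $d$ with normalised volume $m$. Let $f:M\to M$ be a $C^{1+\alpha}$ local diffeomorphism, $0<\alpha<1$; diffeomorphisms are included. Let $\mu=hm$ be an invariant probability measure. Write $S_n\varphi=\sum_{s<n}\varphi\circ f^s$ and

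$$\mathrm{Cor}_n(\varphi,\psi)=\Big|\int\varphi\cdot\psi\circ f^n\,d\mu-\int\varphi\, d\mu\int\psi\, d\mu\Big|,\qquad \mathrm{LD}(\varphi,\eta,n)=\mu\Big\{\Big|\frac{S_n\varphi}{n}-\int\varphi\, d\mu\Big|>\eta\Big\}.$$

We use three properties.

- $\mu$ is *exponentially mixing* if $\mathrm{Cor}_n(\varphi,\psi)\le Ce^{-\kappa n}\|\varphi\|_{\rm Lip}\|\psi\|_{\rm Lip}$ for some $\kappa>0$. By smoothing, any Hölder or $C^r$ norm gives the same notion.
- Correlations *decay against $L^\infty$ at rate $r_n$* if $\mathrm{Cor}_n(\varphi,\psi)\le Cr_n\|\varphi\|_{\rm Lip}\|\psi\|_\infty$.
- $\mu$ has *exponential large deviations* if $\mathrm{LD}(\varphi,\eta,n)$ decays exponentially in $n$ for every continuous $\varphi$ and every $\eta>0$.

A *Gibbs–Markov induced map for $\mu$*, or Young tower, consists of a connected open set $U$, a partition (mod $m$) of $U$ into open sets $U_i$, and a return time $R$ equal to a constant $R_i$ on $U_i$. We require that each $F=f^{R_i}:U_i\to U$ is a diffeomorphism and that, for $x,y\in U_i$ and $0\le k\le R_i$,

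$$\operatorname{dist}(x,y)\le\tfrac12\operatorname{dist}(Fx,Fy),\qquad \operatorname{dist}(f^kx,f^ky)\le C\operatorname{dist}(Fx,Fy),$$
$$\log\left|\frac{\det DF(x)}{\det DF(y)}\right|\le C\operatorname{dist}(Fx,Fy)^\alpha .$$

We also require $\mu=\sum_{k\ge0}f^k_*(\nu|_{\{R>k\}})$ for an $F$-invariant measure $\nu$ with density bounded above and below on $U$. The induced map is *aperiodic* if $\gcd\{R_i\}=1$.

### Previous results

The following two theorems are used in the proofs of Theorems B and C.

**(Y)** (Young [Y, Theorems 1–3].) Suppose $\mu$ has an aperiodic Gibbs–Markov induced map. If $m(R>n)$ decays exponentially, then correlations against $L^\infty$ decay exponentially. If $m(R>n)=O(n^{-\beta-1})$ with $\beta>0$, they decay at rate $n^{-\beta}$.

**(M)** (Melbourne [M, Theorem 1.2]; also [AFLV, Theorem C].) Decay against $L^\infty$ at rate $n^{-\beta}$, $\beta>0$, implies $\mathrm{LD}(\varphi,\eta,n)=O(n^{-\beta})$ for every Lipschitz $\varphi$ and $\eta>0$.

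Alves, Freitas, Luzzatto and Vaienti [AFLV] asked whether (Y) can be reversed for expanding measures. From decay at rate $n^{-\beta}$ they obtained the tail $n^{-\beta+1}$. Bunimovich and Su [BS] improved this to $n^{-\beta}$. Alves, Matias and Melbourne [AMM] record this as the best available result. It is one power short of a converse.

From exponential decay against $L^\infty$, [AFLV] obtained large deviations of order $e^{-cn^{1/3}}$, and tails of that order when $h$ is bounded below on its support. They reached exponential bounds only by assuming summable decay against $L^1$, and asked whether the obstruction is technical or real. Aimino and Freitas [AF] improved the exponent $1/3$ to $1/2$.

For invertible maps, decay against $L^\infty$ is impossible. The bound $e^{-c\sqrt n}$ is proved in [AMM] from exponential decay against bounded functions constant on stable leaves, together with contraction of those leaves. That paper remarks that decay for Hölder observables alone "seems insufficient". Dolgopyat, Kanigowski and Rodriguez Hertz [DKR] proved that exponentially mixing smooth measures are Bernoulli, by a method that gives no rates. Kim and Mor [KM] deduced sub-Gaussian large deviation bounds from exponential mixing for diagonalisable translations on homogeneous spaces.

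### New results

Put $h_r(x)=\operatorname{ess\,inf}_{B(x,r)}h$. Call $h$ *tame* if there are $C_0\ge1$ and $\gamma\in(0,1]$ such that

$$\mu\{h>C_0h_r\}\le C_0r^\gamma\qquad\text{for all }r>0 .$$

Every density bounded above and below is tame. So is every Hölder density, even one with zeros.

**Theorem A.** *If $\mu$ is exponentially mixing and has a tame density, then $\mu$ has exponential large deviations. In particular, this holds for every exponentially mixing volume-preserving $C^{1+\alpha}$ diffeomorphism.*

In the next two theorems, $\mu$ is ergodic and all its Lyapunov exponents are positive. This includes the ergodic expanding measures of local diffeomorphisms in [AFLV]. No regularity or lower bound is assumed for $h$.

**Theorem B.** *The following are equivalent.*

1. *Correlations against $L^\infty$ decay exponentially.*
2. *$\mu$ is exponentially mixing and $h$ is tame.*
3. *$\mu$ is mixing and has exponential large deviations.*
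4. *$\mu$ has an aperiodic Gibbs–Markov induced map with exponential tail.*

**Theorem C.** *For each $\beta>0$ the following are equivalent.*

1. *Correlations against $L^\infty$ decay at rate $n^{-\beta}$.*
2. *$\mu$ is mixing and $\mathrm{LD}(\varphi,\eta,n)=O(n^{-\beta})$ for all Lipschitz $\varphi$ and $\eta>0$.*
3. *$\mu$ has an aperiodic Gibbs–Markov induced map with $m(R>n)=O(n^{-\beta-1})$.*

The rates in Theorem A are not explicit, and we do not treat critical points or singularities. The base of our tower lies between two concentric balls, but need not be a ball as in [AFLV]. This makes no difference to (Y).

### Idea of the proof of Theorem A

Deviating orbits need not have the Lyapunov exponents of $\mu$. We therefore consider all joint values of the Birkhoff average and the finite-time exponents that occur with subexponential probability. We choose an exposed point $z^*$ of this set and do finite-time Pesin theory relative to $z^*$.

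Each orbit is cut into blocks whose lengths are proportional to the current failure of Pesin regularity. Exponential mixing bounds the probability of exceptional blocks as though the blocks were independent. Extremality then forces most blocks to have average close to $z^*$. This restores regularity, so most of the time is spent in blocks of one fixed length. On those blocks the ergodic theorem gives a contradiction.

Thickening an unstable disc in order to apply mixing goes back to Margulis, and a nonuniform version is central to [DKR]. Sections 7 and 8 use hyperbolic times [ABV] and nice sets [RL, P]. The induction bounding the nice set follows Dobbs [D1]. For induced maps as first returns in the natural extension, compare [D2].

## 2. Tame densities

In §§2–6 we assume the hypotheses of Theorem A. Write $x_s=f^sx$, and let $Y^r$ be the open $r$-neighbourhood of a set $Y$. Fix $K\ge1$ with $\|Df\|,\|Df^{-1}\|,|\det Df|\le e^K$. Define

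$$\omega(x)=\inf\{T\ge0:\ h\ge e^{-T}\text{ a.e. on }B(x,e^{-T})\}\in[0,\infty].$$

**Lemma 1.**

(i) $\mu(Y)\le C\,m(Y)^{\gamma/(d+\gamma)}$ for all Borel sets $Y$.

(ii) $\omega\circ f\le\omega+K$ and $\mu\{\omega>T\}\le Ce^{-\gamma T}$. If $\omega(y)\le T$ and $\operatorname{dist}(x,y)\le e^{-T}/2$, then $\omega(x)\le T+1$.

(iii) There is $\kappa_1>0$ with the following property. If $e^{-\kappa_1L}\le\sigma\le\frac12$, and $\mathcal T,Y$ are Borel sets with $h\ge\sigma$ a.e. on $\mathcal T^\sigma$, then
$$m(\mathcal T\cap f^{-L}Y)\le C\,m(\mathcal T^\sigma)\,\big(\mu(Y^\sigma)+\sigma\big).$$

*Proof.* (i) For $r\le1$ we have $h_r\le Cr^{-d}$, so $\mu(Y)\le Cr^{-d}m(Y)+C_0r^\gamma$. Optimise in $r$.

(ii) Invariance gives $h\circ f\ge e^{-K}h$ a.e., and path lifting gives $f(B(x,r))\supset B(fx,e^{-K}r)$. This proves the first claim. If $\omega(x)>T$, then $h(x)>C_0h_{e^{-T}}(x)$ or $h(x)<C_0e^{-T}$. This proves the second. The third follows from inclusion of balls.

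(iii) Assume $\mathcal T\neq\emptyset$ and put $s=\sigma^{(d+1)/\gamma}\le\sigma/2$. Cover $\mathcal T$ by finitely many balls $B(p_i,s)$ with $p_i\in\mathcal T$. Let $\varphi_i:M\to[0,1]$ be $s^{-1}$-Lipschitz, equal to $1$ on $B(p_i,s)$ and to $0$ off $B(p_i,2s)$. Set
$$\varphi=\max_i\ \varphi_i/h_{2s}(p_i).$$
Then $\varphi h\ge1$ a.e. on $\mathcal T$, and $\varphi$ vanishes off $\mathcal T^\sigma$. Also $\varphi h_{4s}\le1$, $\varphi\le1/\sigma$ and $\|\varphi\|_{\rm Lip}\le 2/(s\sigma)$. By tameness, and because $m(\mathcal T^\sigma)\ge\sigma^d/C$,
$$\int\varphi\,d\mu\le C_0m(\mathcal T^\sigma)+\sigma^{-1}C_0(4s)^\gamma\le Cm(\mathcal T^\sigma).$$
Apply exponential mixing to $\varphi$ and $\psi=(1-\operatorname{dist}(\cdot,Y)/\sigma)^+$. The error is at most $Ce^{-\kappa L}/(s\sigma^2)$. For small $\kappa_1$ this is at most $C\sigma^{d+1}$. ∎

## 3. Unstable graphs in finite time

In §§3–4 fix $j\in\{0,\dots,d\}$ and $\chi>0$. Fix $\varepsilon\in(0,1)$ so small that
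$$a:=8\varepsilon/\alpha\quad\text{satisfies}\quad 6a\le\chi,\qquad 7a\le\kappa_1 .$$
Constants $C$, and terms $o(1)$ as $L\to\infty$, may depend on these choices but not on points or times. Zero-dimensional volume means counting measure.

Given integers $t\ge L$, put $w(s)=L+t-s$. For a $j$-plane $E\subset T_xM$ put $E_s=Df^sE$. Call $E$ *$(t,L)$-regular* if, for all $0\le s\le s'\le t$,

$$\|(Df^{s'-s}|_{E_s})^{-1}\|\le e^{-\chi(s'-s)+\varepsilon w(s)},\qquad \|Df^{s'-s}:T_{x_s}M/E_s\to T_{x_{s'}}M/E_{s'}\|\le e^{\varepsilon w(s)}. \tag{1}$$

Use normal coordinates $\zeta=(u,v)\in E_s\times E_s^\perp$ at $x_s$. In these coordinates $f$ takes the form

$$u_{s+1}=A_su_s+B_sv_s+n_s^1,\qquad v_{s+1}=D_sv_s+n_s^2, \tag{2}$$

where $n_s=\mathcal N_s(\zeta_s)$, $\mathcal N_s(0)=0$, $\|D\mathcal N_s(\zeta)\|\le C|\zeta|^\alpha$ and $\|B_s\|\le C$.

**Lemma 2.** Let $L$ be large and let $E$ be $(t,L)$-regular. Let $(a',\varepsilon')$ be either $(a,8\varepsilon)$ or $(2a,4\varepsilon)$, and put $\rho_s=e^{-a'w(s)}$. Let $0\le s_0\le\tau\le t$, and let
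$$g:\{u\in E_{s_0}:|u|\le\rho_{s_0}\}\to E_{s_0}^\perp$$
be $C^1$ with $\|Dg\|\le e^{-\varepsilon'w(s_0)}$. Call an orbit segment $(\zeta_s)_{s_0\le s\le\tau}$ *admissible* if it starts on the graph of $g$ and $|\zeta_s|\le\rho_s$ throughout. Suppose that $u\in E_\tau$ satisfies

$$\theta(u):=e^{\varepsilon'w(s_0)}\frac{|g(0)|}{\rho_{s_0}}+e^{\varepsilon w(\tau)}\frac{|u|}{\rho_\tau}<\frac12 .$$

Then:

(a) There is exactly one admissible segment with $u_\tau=u$. It is $C^1$ in $u$, and $|\zeta_s|\le2\theta(u)\rho_s$.

(b) At each time $s$, the image of the tangent plane to the graph at $\zeta_{s_0}$ has slope at most $e^{-(\varepsilon'-3\varepsilon)w(s)}$ over $E_s$.

(c) The Jacobian of $f^{\tau-s_0}$ on that tangent plane is within a factor $2$ of its Jacobian on $E_{s_0}$.

*Proof.* Put $\|\zeta\|=\max_s|\zeta_s|/\rho_s$. First regard (2) as a linear problem with prescribed data $u_\tau$, $v_{s_0}$ and $(n_s)$. Suppose that
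$$|v_{s_0}|\le\vartheta e^{-\varepsilon'w(s_0)}\rho_{s_0},\qquad |n_s|\le\vartheta e^{-\varepsilon'w(s)}\rho_s .$$
Solving forwards and using (1) gives

$$|v_s|\le2\vartheta\sum_{p\le s}e^{-(\varepsilon'-\varepsilon)w(p)}\rho_p\le C\vartheta e^{-(\varepsilon'-\varepsilon)w(s)}\rho_s. \tag{3}$$

Solving backwards gives
$$u_s=(A_{\tau-1}\cdots A_s)^{-1}u_\tau-\sum_{p=s}^{\tau-1}(A_p\cdots A_s)^{-1}(B_pv_p+n_p^1).$$
Since $a'+\varepsilon'\le\chi/2$, the first term has norm at most $e^{\varepsilon w(\tau)}|u_\tau|\rho_s/\rho_\tau$. The sum is dominated by a geometric series and has norm at most $C\vartheta e^{-(\varepsilon'-2\varepsilon)w(s)}\rho_s$. Therefore

$$\|\zeta\|\le e^{\varepsilon w(\tau)}|u_\tau|/\rho_\tau+Ce^{-2\varepsilon L}\vartheta. \tag{4}$$

Now send a sequence $\zeta$ in the unit ball to the solution of the linear problem with data $u$, $g(u_{s_0})$ and $\mathcal N_s(\zeta_s)$. On this ball $\|D\mathcal N_s\|\le Ce^{-\varepsilon'w(s)}$. By (4), for large $L$ this map is a $\frac12$-contraction, and it sends $0$ to a sequence of norm at most $\theta(u)$. Its fixed points are the admissible segments with $u_\tau=u$. The contraction principle and the implicit function theorem give (a).

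The orbit $\dot\zeta$ of a vector tangent to the graph, restricted to $[s_0,s]$, solves the linear problem with $\vartheta=C\|\dot\zeta\|$. By (4) with terminal time $s$, we have $\|\dot\zeta\|\le2e^{\varepsilon w(s)}|\dot u_s|/\rho_s$. Then (3) gives $|\dot v_s|\le Ce^{-(\varepsilon'-2\varepsilon)w(s)}|\dot u_s|$, which proves (b).

The logarithms of the two one-step Jacobians at time $s$ therefore differ by at most $Ce^{-\varepsilon w(s)}$. These errors sum to $o(1)$, which proves (c). ∎

In particular, as $u$ ranges over a ball on which $\theta(u)<\frac12$, the initial points form an embedded disc. The map $f^{\tau-s_0}$ sends this disc diffeomorphically onto a graph over that ball.

## 4. A product estimate

Cover $M$ by finitely many coordinate balls $O$, each compactly contained in a larger coordinate ball $O'$ whose chart extends beyond its closure. A plane field or flag field on $O$ is *constant* if it is constant in these coordinates.

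**Proposition 3.** There are $C_*\ge1$ and $L_0$ with the following property. Let $E(x)$ be a constant $j$-plane field on $O$. Take finitely many pairs of integers $t_i\ge L_i\ge L_0$ such that the intervals $[t_i-L_i,t_i+3L_i]$ are disjoint, and take Borel sets $Y_i$. Let $\mathcal E$ be the set of $x\in O$ such that, for every $i$,
$$E(x)\text{ is }(t_i,L_i)\text{-regular},\qquad\omega(x_{t_i-L_i})\le\varepsilon L_i,\qquad x_{t_i}\in Y_i .$$
Then, with $\delta_i=e^{-aL_i}$,
$$m(\mathcal E)\le C_*\prod_iC_*\big(\mu(Y_i^{\delta_i})+\delta_i\big).$$

It is essential that each factor loses only a constant, and not a factor $e^{C\varepsilon L_i}$.

*Proof.* The plane field foliates $O'$ by parallel discs $\Gamma$. By Fubini it suffices to bound the induced volume $m_\Gamma(\mathcal E\cap\Gamma)$. Replace $\mathcal E$ by $\mathcal E\cap\Gamma$.

Fix one index $i$ and drop it from the notation. Put
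$$k=t-L,\qquad\rho_s=e^{-aw(s)},\qquad r=e^{-3aL},\qquad\sigma=e^{-7aL},\qquad q=\mu(Y^{\delta})+\delta.$$
For $\tau\in\{k,t\}$ define a metric on $\Gamma$ by
$$\operatorname{dist}_\tau(x,y)=\max\Big\{\frac{\operatorname{dist}(x_\tau,y_\tau)}r,\ \max_{0\le s\le\tau}\frac{\operatorname{dist}(x_s,y_s)}{\rho_s}\Big\}.$$
Let $V_\tau(x,\cdot)$ denote its open balls, and let $\mathcal U_\tau=\bigcup_{x\in\mathcal E}V_\tau(x,\frac14)$. We claim that

$$m_\Gamma(\mathcal U_t)\le Cq\,m_\Gamma(\mathcal U_k). \tag{5}$$

This implies the proposition. Indeed, let $(t',L')$ be the next pair in time. Then $L'+t'\ge t+3L$, so its weights at times $s\le t$ are at most $e^{-a(3L+t-s)}$. Hence its set $\mathcal U_{k'}$ is contained in $\mathcal U_t$. The inequalities (5) can therefore be chained, and the last set contains $\mathcal E$.

**Step 1: volumes of balls.** Let $J_\tau$ be the Jacobian of $f^\tau|_\Gamma$. Near $x\in\mathcal E$, the disc $\Gamma$ is a graph with $g(0)=0$ and $\|Dg\|\le C\rho_0\le e^{-8\varepsilon w(0)}$. Apply Lemma 2 with parameters $(a,8\varepsilon)$ and $s_0=0$. For $|u|\le r$ we have $\theta(u)\le e^{-(a-2\varepsilon)L}=o(1)$.

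The endpoints of these admissible segments form a graph $W_\tau(x)$ over $\{|u|\le r\}$. It passes through the origin and has slope at most $e^{-5\varepsilon w(\tau)}$. By uniqueness, every $y\in V_\tau(x,1)$ starts one of these segments. Thus $y_\tau\in W_\tau(x)$, the tangent plane there is $Df^\tau T_y\Gamma$, and

$$\operatorname{dist}(x_s,y_s)=o(1)\rho_s\quad(s\le\tau),\qquad\tfrac12\le J_\tau(y)/J_\tau(x)\le2. \tag{6}$$

Conversely, the segments with $|u|\le r/16$ start in $V_\tau(x,\frac18)$. So the balls about $x$ with radii between $\frac18$ and $1$ have volume comparable to $r^j/J_\tau(x)$.

Let $\Sigma_\tau$ be a maximal $\frac14$-separated subset of $\mathcal E$ for $\operatorname{dist}_\tau$. The $\frac18$-balls about its points are disjoint, and the $\frac12$-balls cover $\mathcal U_\tau$. Hence

$$m_\Gamma(\mathcal U_\tau)\asymp\sum_{x\in\Sigma_\tau}r^j/J_\tau(x). \tag{7}$$

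Fix $x^0\in\Sigma_k$ and let $\Sigma=\Sigma_t\cap V_k(x^0,\frac14)$. As $x^0$ varies, these sets cover $\Sigma_t$. By (7), it suffices to prove

$$\sum_{x\in\Sigma}J_k(x^0)/J_t(x)\le Cq. \tag{8}$$

**Step 2: transfer to parallel discs.** Let $W=W_k(x^0)$. In the coordinates at $x^0_k$, consider its vertical translates $W+v$ with $|v|\le\sigma$.

Let $x\in\Sigma$. Then $x_k\in W$ is within $r/4$ of the centre, and $T_{x_k}W=Df^kE(x)$. All tangent planes of $W+v$ are within $Ce^{-10\varepsilon L}$ of this plane. The change to normal coordinates at $x_k$ has derivative within $O(r)$ of a fixed isometry. In the coordinates at $x_k$, the disc $W+v$ therefore contains the graph of a function $g$ on $\{|u|\le e^{-4aL}\}$ with
$$|g(0)|\le C\sigma,\qquad\|Dg\|\le e^{-8\varepsilon L}=e^{-4\varepsilon w(k)}.$$

Apply Lemma 2 along the orbit of $x$, with parameters $(2a,4\varepsilon)$, $s_0=k$ and $\tau=t$. Its radii are now $\rho_s^2$. We have $\theta(0)\le Ce^{-2aL}$, and $\theta(u)=o(1)$ for $|u|\le r$. The endpoint for $u=0$ is thus at distance at most $Ce^{-4aL}=o(r)$ from $x_t$.

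Let $P_v(x)\subset W+v$ be the set of initial points of the segments with $|u|\le r/20$. Every $y\in P_v(x)$ satisfies

$$\operatorname{dist}(f^{s-k}y,x_s)\le\rho_s^2\quad(k\le s\le t),\qquad\operatorname{dist}(f^Ly,x_t)\le r/10. \tag{9}$$

In particular $P_v(x)\subset f^{-L}Y^r$. By Lemma 2(c) and (6),
$$\operatorname{vol}_jP_v(x)\ge C^{-1}r^jJ_k(x^0)/J_t(x).$$

For fixed $v$, the sets $P_v(x)$, $x\in\Sigma$, are disjoint. Suppose that $P_v(x)$ and $P_v(x')$ meet. For $s\le k$, compare both orbits with that of $x^0$ by (6). For $s\ge k$, use (9). This gives $\operatorname{dist}_t(x,x')\le\frac15$, so $x=x'$.

**Step 3: mixing.** Let $\mathcal T=\bigcup_{|v|\le\sigma}(W+v)$. Then $m(\mathcal T^\sigma)\le Cr^j\sigma^{d-j}$. Moreover $\mathcal T^\sigma\subset B(x^0_k,e^{-\varepsilon L})$, where $h\ge e^{-\varepsilon L}\ge\sigma$ a.e. Integrate the estimate of Step 2 over $v$ and apply Lemma 1(iii):
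$$r^j\sigma^{d-j}\sum_{x\in\Sigma}\frac{J_k(x^0)}{J_t(x)}\le C\,m(\mathcal T\cap f^{-L}Y^r)\le Cr^j\sigma^{d-j}\big(\mu(Y^{2r})+\sigma\big).$$
This proves (8). ∎

## 5. An extremal deviation

Call a sequence of sets *negligible* if their $\mu$-measures decay exponentially. Suppose that Theorem A fails. Then there are a continuous $\varphi$ with $\int\varphi\,d\mu=0$ and an $\eta>0$ such that the sequence $\{S_n\varphi>\eta n\}$ is not negligible.

The derivative acts on the compact bundle of complete flags $\xi=(\xi_1\subset\dots\subset\xi_d=T_xM)$. Define $b(\xi)\in\mathbb R^d$ by
$$b_1+\dots+b_i=\log\operatorname{Jac}(Df|_{\xi_i}).$$
In orthonormal bases adapted to $\xi$ and $Df\xi$, the derivative is upper triangular with diagonal entries $\pm e^{b_i}$. Put $G(\xi)=(\varphi(x),b(\xi))\in\mathbb R^{1+d}$, with coordinates numbered $0,\dots,d$.

Let $Z$ be the set of $z\in\mathbb R^{1+d}$ such that, for every $\delta>0$, the sequence
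$$\{x:\ |S_nG(\xi)/n-z|<\delta\text{ for some flag }\xi\text{ at }x\}$$
is not negligible. The set $Z$ is compact. By a finite covering argument, it contains a point with $z_0\ge\eta$, and for every $\delta>0$ the sequence

$$\{x:\ \operatorname{dist}(S_nG(\xi)/n,Z)\ge\delta\text{ for some flag }\xi\text{ at }x\}\quad\text{is negligible}. \tag{10}$$

Fix a sufficiently fine finite net of flags in $\mathbb R^d$. It gives finitely many constant flag fields on the balls $O$, which we call *reference fields*. Given $x$ and $n$, choose a member of the net close to the flag of singular directions of $Df^n(x)$, computed in a chart at $x$. Its unit $i$-vector has inner product at least $\frac12$ in absolute value with the top singular $i$-vector. So some reference field $\xi'$ satisfies

$$\operatorname{Jac}(Df^n|_{\xi'_i(x)})\ge C^{-1}\|\wedge^iDf^n(x)\|\qquad\text{for all }i, \tag{11}$$

with $C$ independent of $x$ and $n$.

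**Lemma 4.** There are $z^*=(z_0^*,\lambda_1,\dots,\lambda_d)\in Z$ and a linear functional $\Lambda$ such that:

(a) $z_0^*>0$ and $\lambda_1\ge\dots\ge\lambda_d$.

(b) For each $\eta_1>0$ there is $C_1>0$ with $|z-z^*|\le\eta_1+C_1\Lambda(z^*-z)$ for all $z\in Z$.

(c) For each $\delta>0$ there is a reference field $\xi$ such that the sequence $\{x:|S_nG(\xi(x))/n-z^*|<\delta\}$ is not negligible.

*Proof.* The support function of $Z$ is convex, hence differentiable almost everywhere. So almost every functional $\Lambda(z)=\sum c_iz_i$ has a unique maximiser $z^*$ on $Z$. Choose such a functional with $c_1>\dots>c_d$, and so close to $z\mapsto z_0$ that $z_0^*>0$. Part (b) follows by compactness.

Let $\delta'>0$. By (10), there is a non-negligible sequence of sets of points $x$ with two properties: some flag at $x$ has average within $\delta'$ of $z^*$, and every flag at $x$ has average within $\delta'$ of $Z$.

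For such an $x$, take $\xi'$ as in (11) and put $z'=S_nG(\xi'(x))/n$. Up to a bounded error, $\xi'(x)$ maximises every partial sum $S_n(b_1+\dots+b_i)$. The sum with $i=d$ does not depend on the flag. Summation by parts therefore gives
$$\Lambda(z')\ge\Lambda(z^*)-\|\Lambda\|\delta'-C/n .$$
Also $\operatorname{dist}(z',Z)<\delta'$. Uniqueness of the maximiser forces $|z'-z^*|<\delta$ when $\delta'$ is small and $n$ is large. There are finitely many reference fields, so (c) follows.

By (11), $(z'_1,\dots,z'_d)$ is within $C/n$ of $1/n$ times the nonincreasing vector of logarithms of the singular values. Since $\delta$ is arbitrary, the $\lambda_i$ are nonincreasing. ∎

Let $j$ be the number of positive $\lambda_i$. Put $\chi=\lambda_j$, or $\chi=1$ if $j=0$. Fix $\varepsilon$ and $a$ as in §3, and put $\Delta=\varepsilon/(3d)$. Enlarge $K$ so that $|G-z^*|\le K$.

Fix a reference field $\xi$ on a ball $O$. All constants below are uniform in this choice. For $x\in O$ define
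$$X(t)=S_tG(\xi(x))-tz^*,\qquad\Omega(t)=\max_{0\le s\le t}\Big(|X(t)-X(s)|+\omega(x_s)-\Delta(t-s)\Big).$$

**Lemma 5.** If $L$ is large, $t\ge L$ and $\Omega(t)\le\Delta L$, then $\xi_j(x)$ is $(t,L)$-regular and $\omega(x_{t-L})\le\varepsilon L$.

*Proof.* For $p\le t$ we have $|X(t)-X(p)|+\omega(x_p)\le\Delta w(p)$. This gives the bound on $\omega$. It also gives
$$|X(p')-X(p)|\le2\Delta w(s)\qquad(s\le p\le p'\le t).$$

An entry of a product of $l=s'-s$ triangular matrices is a sum of at most $(l+2)^d$ terms. Each term is a product of at most $d-1$ off-diagonal entries and at most $d$ runs of consecutive diagonal entries with a fixed index.

For the inverse of the restriction to $\xi_j$, a run of length $l'$ has modulus at most $e^{-\chi l'+2\Delta w(s)}$. For the quotient by $\xi_j$, a run has modulus at most $e^{2\Delta w(s)}$. The off-diagonal entries are bounded. So (1) holds with $C(l+2)^de^{2d\Delta w(s)}$ in place of $e^{\varepsilon w(s)}$. This is smaller than $e^{\varepsilon w(s)}$ for large $L$, since $w(s)\ge\max(l,L)$. ∎

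## 6. Proof of Theorem A

The distance $e_s$ between two flag orbits over $x$ and $y$ satisfies $e_{s+1}\le Ce_s+C\operatorname{dist}(x_s,y_s)^\alpha$, and $G$ is uniformly continuous. Hence there is $K_1\ge2$ with the following property. If $\operatorname{dist}(x,y)\le e^{-K_1\ell}$, then every flag at $x$ has a companion flag at $y$ whose sum $S_\ell G$ differs from its own by $o(\ell)$, uniformly. Fix an integer $Q$ with
$$Q\Delta\ge2(K+3),\qquad Qa\ge K_1 .$$
We shall choose a small $\delta>0$, then a small $p>0$, and then a large integer $N$.

**Rare sets.** For each positive multiple $\ell$ of $N$, let $Y_\ell$ be the set of points $y$ satisfying at least one of the following:

- $\omega(y)>2\ell$;
- $\operatorname{dist}(S_\ell G(\xi')/\ell,Z)>\delta$ for some flag $\xi'$ at $y$;
- $\ell=N$ and $S_N\varphi(y)/N>z_0^*/2$.

For large $N$, the $e^{-K_1\ell}$-neighbourhood of $Y_\ell$ lies in the set defined in the same way with all three thresholds halved. The first two conditions then have exponentially small probability in $\ell$, by Lemma 1(ii) and (10). The probability of the third tends to zero as $N\to\infty$, by the ergodic theorem. So for any $\delta>0$ and $p\in(0,1)$, all large $N$ satisfy

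$$C_*\Big(\mu\big(Y_\ell^{\,e^{-aQ\ell}}\big)+e^{-aQ\ell}\Big)\le p^{\ell/N}\qquad(\ell=N,2N,\dots). \tag{12}$$

**Blocks.** Let $n$ be a multiple of $N$, and let $x\in O$ satisfy $\omega(x)<\infty$. Partition $[0,n)$ into blocks $[t_i,t_{i+1})$, starting from $t_0=0$. The length $\ell_i=t_{i+1}-t_i$ is the least positive multiple of $N$ with $\Omega(t_i)\le2(K+3)\ell_i$, except that the last block is truncated at $n$.

A block is *short* if $\ell_i=N$ and *long* otherwise. It is *rare* if $x_{t_i}\in Y_{\ell_i}$. By construction,

$$\Omega(t_i)\le\Delta Q\ell_i\ \text{ except possibly for the last block},\qquad\Omega(t_i)\ge(K+3)\ell_i\ \text{ for long blocks}. \tag{13}$$

**Lemma 6.** There is $\delta>0$ such that, for every $N$ and all large multiples $n$ of $N$, the following holds. If $|X(n)|\le2\delta n$ and $\omega(x)\le\delta n$, then the rare blocks have total length greater than $\delta n$.

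*Proof.* Choose $\eta_1>0$ with $\eta_1(1+4/z_0^*+3/\Delta)\le\frac12$. Take $C_1$ from Lemma 4(b), and put
$$C_2=1+C_1\|\Lambda\|,\qquad\delta=\frac{\eta_1}{C_2(K+3)}.$$
Suppose that the rare blocks have total length at most $\delta n$. Let $y_i=X(t_{i+1})-X(t_i)$.

For a non-rare block, $z^*+y_i/\ell_i$ is within $\delta$ of $Z$. Lemma 4(b) gives
$$|y_i|+C_1\Lambda(y_i)\le(\eta_1+C_2\delta)\ell_i .$$
For a rare block the left side is at most $C_2K\ell_i$. Since $\sum y_i=X(n)$, summation gives

$$\sum_i|y_i|\le\eta_1n+C_2(K+3)\delta n=2\eta_1n. \tag{14}$$

A non-rare short block has $|y_i|\ge z_0^*N/2$, as its zeroth coordinate shows. These blocks therefore have total length at most $4\eta_1n/z_0^*$.

To treat long blocks, split the maximum defining $\Omega(t_{i+1})$ into $s\le t_i$ and $s>t_i$. Using $\omega\circ f\le\omega+K$, we get
$$\Omega(t_{i+1})\le\max\big\{\Omega(t_i)+|y_i|-\Delta\ell_i,\ \ \omega(x_{t_i})+K\ell_i\big\}.$$
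We always have $\omega(x_{t_i})\le\Omega(t_i)$. For a non-rare block the second entry is at most $(K+2)\ell_i$. If the block is also long, this is at most $\Omega(t_i)-\Delta\ell_i$, by (13). So $\widetilde\Omega=\max\{\Omega,(K+2)N\}$ satisfies

$$\widetilde\Omega(t_{i+1})-\widetilde\Omega(t_i)\le\begin{cases}K\ell_i&\text{for rare blocks},\\ |y_i|&\text{for non-rare short blocks},\\ |y_i|-\Delta\ell_i&\text{for non-rare long blocks}.\end{cases}$$

Sum these inequalities, using (14), $\widetilde\Omega(n)\ge0$ and $\widetilde\Omega(0)\le\delta n+(K+2)N$. The non-rare long blocks then have total length at most $(3\eta_1n+(K+2)N)/\Delta$.

Adding the three kinds of block gives $n\le n/2+(K+2)N/\Delta$. This is false for large $n$. ∎

Fix this $\delta$. Choose $p$ with $3p^{\delta/(24Q)}<1$. Then choose $N$ so large that (12) holds, and that Proposition 3 and Lemma 5 apply to all $L\ge N$.

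**Lemma 7.** The set of $x\in O$ whose rare blocks have total length greater than $\delta n$ has $\mu$-measure exponentially small in $n$.

*Proof.* Let $\vartheta=\delta/(2Q+4)$. By invariance and (12), the points having a rare block longer than $\vartheta n$ have $\mu$-measure at most $n^2p^{\vartheta n/N}$.

Take any other $x$ in the set. From its rare blocks discard the last block of $[0,n)$, if it is rare, and those with $t_i<Q\ell_i$. The latter lie in $[0,(Q+1)\vartheta n]$. The remaining rare blocks have total length at least $\delta n/2$.

For each of them put $L_i=Q\ell_i\le t_i$. By (13) and Lemma 5, $x$ satisfies the three conditions of Proposition 3 for $(t_i,L_i)$, with $E=\xi_j$ and target $Y_{\ell_i}$. The intervals $[t_i-L_i,t_i+3L_i]$ cover these blocks. Vitali's covering lemma gives a disjoint subfamily of total length at least $\delta n/6$. For this subfamily,
$$\sum\ell_i\ge\frac{\delta n}{24Q}.$$

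There are at most $3^{n/N}$ families of disjoint blocks in $[0,n)$ with endpoints in $N\mathbb Z$. By Proposition 3 and (12), the set of these $x$ has volume at most
$$C_*\big(3p^{\delta/(24Q)}\big)^{n/N}.$$
Lemma 1(i) turns this into an exponential bound for $\mu$. ∎

By Lemmas 6, 7 and 1(ii), $\mu\{x\in O:|X(n)|\le2\delta n\}$ decays exponentially along multiples of $N$. Since $X$ has bounded increments, the full sequence $\{|X(n)|<\delta n\}$ is negligible. This holds for every reference field, contradicting Lemma 4(c). **Theorem A is proved.** ∎

## 7. The density of an expanding measure

From now on, $\mu=hm$ is ergodic with positive Lyapunov exponents. We no longer assume that $h$ is tame.

For some $N$ we have $\int\log\|(Df^N)^{-1}\|\,d\mu<0$. Fix a Lipschitz function $\psi\ge\frac1N\log\|(Df^N)^{-1}\|$ with $\int\psi\,d\mu=-4c<0$. Splitting an orbit into $N$-blocks in each of the $N$ possible ways, and averaging, gives

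$$\|(Df^n(x))^{-1}\|\le Ce^{S_n\psi(x)}. \tag{15}$$

Since $f$ is a covering map, all inverse branches of all its iterates are defined on any small ball. For a branch $g$ of order $n$, that is, an inverse branch of $f^n$, put
$$g_k=f^{n-k}\circ g,\qquad h_g=(h\circ g)\,|\det Dg|.$$

Let $(\hat f,\hat\mu)$ be the natural extension, acting on full orbits $\hat x=(x_s)_{s\in\mathbb Z}$. Write $\mathbb P_y$ and $\mathbb E_y$ for conditioning on $x_0=y$. For $\mu$-a.e. $y$,
$$\mathbb P_y\big(x_{-n}=g(y)\big)=h_g(y)/h(y).$$

Let $H\ge0$. Call a branch $g$ of order $n$ on a ball $B$ *$H$-good* if
$$S_k\psi\circ g_k\le H-ck\quad\text{on }B\qquad(1\le k\le n).$$

**Lemma 8.** There is $r_0>0$ such that the following holds on every ball $B$ of radius at most $r_0e^{-H}$.

(a) An $H$-good branch satisfies $\|Dg_k\|\le Ce^{H-ck}$ and
$$\log\left|\frac{\det Dg(y)}{\det Dg(y')}\right|\le C\big(e^H\operatorname{dist}(y,y')\big)^\alpha\le\log2 .$$

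(b) If one point $y\in B$ satisfies $S_k\psi(g_ky)\le H-\frac32ck$ for $1\le k\le n$, then $g$ is $H$-good.

*Proof.* Take $r_0$ below the convexity radius. Part (a) follows from (15) and the Hölder continuity of $\log|\det Df|$, by summing a geometric series.

For (b), suppose inductively that $g_{k-1}$ is $H$-good. By (a) and the bound on $Df^{-1}$, we have $\operatorname{diam}g_i(B)\le Cr_0$ for all $i\le k$. For small $r_0$, each term of $S_k\psi\circ g_k=\sum_{i=1}^k\psi\circ g_i$ then varies by at most $c/2$ on $B$. So $g_k$ is $H$-good. ∎

**Lemma 9.** There are a set $M_0$ of full volume and integers $n_i\to\infty$ with the following property. Let $B$ and $H$ be as in Lemma 8, and let $\mathcal A_i$ be any families of $H$-good branches of order $n_i$ on $B$. Then, for $y,y'\in B\cap M_0$,
$$h(y')\ \ge\ \liminf_i\sum_{g\in\mathcal A_i}h_g(y')\ \ge\ \frac14\liminf_i\sum_{g\in\mathcal A_i}h_g(y).$$

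*Proof.* Let $\mathcal L$ be the transfer operator with respect to $m$. Choose positive continuous functions $u_i$ with $\|h-u_i\|_{L^1(m)}\le2^{-i}$. Choose $n_i\ge i$ so that $u_i(x)\le2u_i(x')$ whenever $\operatorname{dist}(x,x')\le1/n_i$.

Let $M_0$ be the set where $\mathcal L^{n_i}h=h$ for all $i$ and $\mathcal L^{n_i}|h-u_i|\to0$. It has full volume because $\mathcal L$ preserves integrals. The first inequality is immediate.

On $M_0$, replacing $h$ by $u_i$ changes both sums by $o(1)$. By Lemma 8(a), $\operatorname{dist}(gy,gy')\le Ce^{-cn_i}\le1/n_i$ for large $i$. After the replacement, corresponding terms therefore differ by a factor of at most $4$. ∎

**Proposition 10.** If correlations against $L^\infty$ decay exponentially, then $h$ is tame.

*Proof.* By duality, the hypothesis says that

$$\int\Big|\mathbb E_y\Phi(x_{-i})-\int\Phi\,d\mu\Big|\,d\mu(y)\le Ce^{-\kappa i}\|\Phi\|_{\rm Lip}. \tag{16}$$

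Let $\tilde\psi=\psi+4c$, and fix $\delta\in(0,1)$ with $\delta\|\tilde\psi\|_\infty\le c/4$. For large $k$ put $l=\lfloor\sqrt k\rfloor$ and $\Phi_k=|S_l\tilde\psi|/l$. Then $\|\Phi_k\|_{\rm Lip}\le Ce^{K\sqrt k}$. Summability of correlations gives $\int\Phi_k\,d\mu\le Ck^{-1/4}$.

By (16) and Markov's inequality, outside a set of $y$ of $\mu$-measure at most $Ce^{-\kappa\delta k/2}$ we have
$$\mathbb E_y\Phi_k(x_{-i})\le Ck^{-1/4}\qquad\text{for all }i\ge\delta k .$$
For every $k'\le k$,
$$\sum_{i=1}^{k'}\tilde\psi(x_{-i})\le\sum_{i=1}^{k}\Phi_k(x_{-i})+2l\|\tilde\psi\|_\infty\le\sum_{\delta k\le i\le k}\Phi_k(x_{-i})+\frac{ck}2 .$$
For the same points $y$, Markov's inequality now gives
$$\mathbb P_y\big(S_{k'}\psi(x_{-k'})>-2ck'\text{ for some }k'\in[k/2,k]\big)\le Ck^{-1/4}.$$

Let $T$ be a large integer, and sum over $k=2T,4T,\dots$. Put $H=(\|\psi\|_\infty+2c)T$. Outside a set of $y$ of $\mu$-measure at most $Ce^{-\kappa\delta T}$,
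$$\mathbb P_y\big(S_k\psi(x_{-k})\le H-2ck\text{ for all }k\ge1\big)\ge\tfrac12 .$$
For such $y\in M_0$, Lemmas 8(b) and 9 give $h\ge h(y)/8$ a.e. on $B(y,r_0e^{-H})$. Since $H$ is proportional to $T$, this is tameness. ∎

## 8. A tower with no loss in the tail

**Proposition 11.** The measure $\mu$ has a Gibbs–Markov induced map, which is aperiodic if $\mu$ is mixing, with the following property. There are Lipschitz functions $\Theta,\Phi$ and $\eta>0$ such that, for all $n\ge1$,

$$\sum_{k\ge n}m(R>k)\le C\Big(\mathrm{LD}(\Theta,\eta,n)+\sum_{i\ge1}\mathrm{LD}(\Phi,\eta,2^in)\Big). \tag{17}$$

*Proof.* Let
$$\hat H=\{\hat x:\ S_k\psi(x_{-k})\le-2ck\text{ for all }k\ge1\}.$$
Almost surely the sums $\sum_{i=1}^k(\psi+2c)(x_{-i})$, $k\ge0$, tend to $-\infty$ and so attain a maximum. At a maximising $k$ we have $\hat f^{-k}\hat x\in\hat H$. Hence $\hat\mu(\hat H)>0$.

Periodic points have $\mu$-measure zero. So there is a nonperiodic point $p$ in the support of the projection of $\hat\mu|_{\hat H}$. Let $B=B(p,r)$ and $B'=B(p,3r)$, with $3r\le r_0$. Let $\mathcal G_n$ be the set of $0$-good branches of order $n$ on $B'$, with $\mathcal G_0=\{\mathrm{id}\}$, and let $\mathcal G=\bigcup_n\mathcal G_n$.

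If $r$ is small, then $f^nB'$ meets $B'$ for no small $n\ge1$. By Lemma 8(a) we may thus assume that

$$g\in\mathcal G_n,\ \ n\ge1,\ \ g(B')\cap B'\ne\emptyset\quad\Longrightarrow\quad\|Dg\|\le\tfrac1{12},\ \ \operatorname{diam}g(B')\le r/2. \tag{18}$$

The family $\mathcal G$ is closed under the truncations $g\mapsto g_k$. If $g,g'\in\mathcal G$ and $g'(B')$ meets $B(p,2r)$, then $g'(B')\subset B'$ and $g\circ g'\in\mathcal G$.

**Step 1: the base.** Let $U$ be the connected component of $\bigcup_{g\in\mathcal G}g(B)$ that contains $B$. We claim that $U\subset B(p,2r)$.

Define $U^{(n)}$ in the same way, using only branches of order at most $n$. Then $U=\bigcup_n U^{(n)}$ and $U^{(0)}=B$. Suppose that $U^{(n-1)}\subset B(p,2r)$. A point of $U^{(n)}\setminus B$ lies in a connected set $V$ which meets $B$ and is a finite union of sets $g(B)$ with orders in $[1,n]$. Let $k$ be the least of these orders, attained by $g$.

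The set $f^kV$ is connected and contains $B$. By truncation it lies in $U^{(n-1)}\subset B'$. So $V$ lies in a single component of $f^{-k}B'$, namely $g(B')$. By (18), $\operatorname{diam}V\le r/2$. This proves the claim.

By the composition property, for $g\in\mathcal G$ the set $g(U)$ is a connected subset of $\bigcup_{g'\in\mathcal G}g'(B)$. Hence

$$g(U)\cap U\ne\emptyset\quad\Longrightarrow\quad g(U)\subset U. \tag{19}$$

**Step 2: the induced map.** For $x\in U$ let
$$R(x)=\min\{n\ge1:\ x\in g(U)\text{ for some }g\in\mathcal G_n\}.$$
Suppose that $g(U)$ meets $g'(U)$, where $g\in\mathcal G_n$, $g'\in\mathcal G_k$ and $k<n$. Applying (19) to $f^k\circ g$ gives $f^kg(U)\subset U$. By connectedness, $g(U)\subset g'(U)$.

It follows that $\{R=n\}$ is a disjoint union of whole sets $g(U)$ with $g\in\mathcal G_n$. The expansion, backward contraction and distortion conditions follow from (18) and Lemma 8(a).

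**Step 3: $R$ is a first return time.** Let $\hat U$ be the set of $\hat x$ such that $x_0\in U$ and, for every $n$, the branch of order $n$ taking $x_0$ to $x_{-n}$ belongs to $\mathcal G_n$. By Lemma 8(b), $\hat U$ contains $\hat H\cap\{x_0\in B\}$, so it has positive measure.

For $\hat x\in\hat U$, truncation and composition show that $\hat f^n\hat x\in\hat U$ if and only if $x_0\in g(U)$ for some $g\in\mathcal G_n$. So the first return time to $\hat U$ is $R(x_0)$.

The projection $\nu$ of $\hat\mu|_{\hat U}$ has density $\lim_n\sum_{g\in\mathcal G_n}h_g$ on $U$, where the limit is decreasing a.e. By Lemma 9, the values of this density at almost any two points are within a factor $4$. Hence $\nu\asymp m|_U$.

By Poincaré recurrence, $R<\infty$ $m$-a.e. on $U$. The measure $\nu$ is $F$-invariant, because the first return map preserves $\hat\mu|_{\hat U}$. Kac's decomposition of the ergodic measure $\hat\mu$ gives $\mu=\sum_kf_*^k(\nu|_{\{R>k\}})$ and

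$$\sum_{k\ge n}\nu(R>k)=\hat\mu\{\hat x:\ \hat f^s\hat x\notin\hat U\text{ for }1\le s\le n\}. \tag{20}$$

If $\mu$ is mixing, then so is $\hat\mu$, and the return times have greatest common divisor $1$.

**Step 4: the probability of no visit.** Define $\beta_0>0$ by
$$4\beta_0=\hat\mu\big(\hat H\cap\{x_0\in B(p,r/2)\}\big).$$
By the ergodic theorem, choose $l$ so that $\Phi=(S_l\psi/l+3c)^+$ has mean at most $c\beta_0/16$. Since $S_k\psi\le S_k\Phi-3ck+2l\|\psi\|_\infty$, there is $k_0$ such that

$$k>k_0,\quad S_k\psi(x)>-\tfrac32ck\quad\Longrightarrow\quad S_k\Phi(x)>ck. \tag{21}$$

Choose a Lipschitz function $\Theta:M\to[0,1]$ which equals $1$ on the compact set
$$\{x:\ \operatorname{dist}(f^{k_0}x,p)\le r/2,\ \ S_k\psi(f^{k_0-k}x)\le-2ck\ \ (1\le k\le k_0)\}$$
and vanishes off the open set
$$\{x:\ f^{k_0}x\in B,\ \ S_k\psi(f^{k_0-k}x)<-\tfrac32ck\ \ (1\le k\le k_0)\}.$$
Its mean is at least $4\beta_0$. Put $\eta=\min\{2\beta_0,c\beta_0/16\}$. Outside a set whose measure is at most the bracket in (17), we have

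$$\sum_{s=1}^n\Theta(x_{s-k_0})\ge2\beta_0n,\qquad\sum_{s=n-k}^{n-1}\Phi(x_s)\le\frac{c\beta_0}4k\quad\text{for all }k\ge2n. \tag{22}$$

Here we used $\Phi\ge0$ to pass from $k=2^in$ to all $k\ge2n$.

Suppose that such an orbit does not visit $\hat U$ at times $1,\dots,n$. At least $2\beta_0n$ times $s\in[1,n]$ have $\Theta(x_{s-k_0})>0$. By Lemma 8(b) and (21), each of them is the right endpoint of an interval $[s-k,s)$ on which $\Phi$ has average greater than $c$.

None of these intervals starts at a time $-k'\le-n$. Its sum would exceed $ck'\ge c(n+k')/2$, contrary to (22). So they all lie in $[-n,n)$, and their union contains at least $2\beta_0n$ integers. Vitali's lemma gives
$$\sum_{s=-n}^{n-1}\Phi(x_s)\ge\tfrac23c\beta_0n,$$
which contradicts (22) with $k=2n$. Together with (20), this proves (17). ∎

**Proof of Theorem B.** Proposition 10 gives (1)⇒(2). Theorem A gives (2)⇒(3). Proposition 11 gives (3)⇒(4). Finally, (4)⇒(1) is (Y). ∎

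**Proof of Theorem C.** The implication (1)⇒(2) is (M), and (3)⇒(1) is (Y). Under (2), the right side of (17) is $O(n^{-\beta})$. Since tails are monotone,
$$n\,m(R>2n)\le\sum_{k\ge n}m(R>k)=O(n^{-\beta}),$$
which gives (3). ∎
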